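\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\tmix}{t^N_{\textup{mix}}}

\title{Boundary-induced phase transitions for\\ non-attractive exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the totally asymmetric simple exclusion process with open boundaries under an arbitrary small finite-range perturbation which conserves particles in the bulk. In general, such a process is not attractive and no stationary measure is known for it. We show that the first-order transition between the low and the high density phase persists, and we locate it exactly. It occurs on a $C^1$ curve along which the currents of two half-line systems agree. The stationary current converges to the smaller of these currents, and the density jumps across the curve. On a segment of size $N$, the mixing time is of order $N$ off the curve and at least of order $N^2$ on it. In place of monotonicity, we use that disagreements between two copies can be traced back along paths which are almost geodesics.
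\end{abstract}

\noindent\textbf{Keywords:} Exclusion process, open boundaries, phase transition, mixing times, coupling\\
\textbf{MSC 2020:} Primary: 60K35 Secondary: 60J27, 82C22, 82C26

\section{Introduction}

A driven particle system between two reservoirs can have a phase transition even in one dimension \cite{Krug}. The basic example is the totally asymmetric simple exclusion process (TASEP) with entry rate $\alpha$ and exit rate $\beta$. For $\alpha,\beta<\frac12$, its density jumps from $\alpha$ to $1-\beta$ when the line $\alpha=\beta$ is crossed \cite{DEHP,L75,SD}. The domain wall theory of \cite{KSKS} and the extremal current principle of \cite{PS} predict that this does not depend on the details of the dynamics. Each boundary produces a phase, the two phases are separated by a wall, and the phase with the smaller current takes over the segment.

The existing proofs of this picture rely on an exact solution, or on attractivity together with explicit stationary measures. Bahadoran \cite{Bah} proved it for attractive systems with product invariant measures, and left open the models which lack one of these two properties. Both are typically lost under an arbitrarily small change of the local rates. In this paper, we establish the first-order transition for \emph{all} small local perturbations of the TASEP, together with its effect on the mixing time.

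We now define the model. Fix a range $r\geq2$ and let $N\geq 3r$. A \textbf{perturbation} $\q=(q,q_L,q_R)$ consists of three families of non-negative rates indexed by pairs $a,b\in\{0,1\}^r$. We only require that $q(a,b)=0$ unless $a$ and $b$ contain the same number of particles. Let $\|\q\|$ be the maximum of $\sum_b q(a,b)$, $\sum_b q_L(a,b)$ and $\sum_b q_R(a,b)$ over all $a$. For $\eta\in\{0,1\}^N$, write $\eta|_z=(\eta(z+1),\dots,\eta(z+r))$, and let $\eta^{z\to b}$ be the configuration in which $\eta|_z$ is replaced by $b$. The \textbf{perturbed TASEP with open boundaries} $(\eta_t)_{t\geq0}$ is generated by
\begin{align*}
\mathcal Lf(\eta)={}&\sum_{x=1}^{N-1}\eta(x)(1-\eta(x+1))\,[f(\eta^{x,x+1})-f(\eta)]\\
&+\alpha(1-\eta(1))\,[f(\eta^{1})-f(\eta)]+\beta\eta(N)\,[f(\eta^{N})-f(\eta)]\\
&+\sum_{b}\sum_{z=0}^{N-r}q(\eta|_z,b)\,[f(\eta^{z\to b})-f(\eta)]+\sum_b q_L(\eta|_0,b)\,[f(\eta^{0\to b})-f(\eta)]\\
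&+\sum_b q_R(\eta|_{N-r},b)\,[f(\eta^{N-r\to b})-f(\eta)] \, .
\end{align*}
Here $\eta^{x,x+1}$ has the values at $x$ and $x+1$ exchanged, and $\eta^x$ has the value at $x$ flipped. After a linear time change, this class contains every exclusion process whose finite-range rates are close to those of the TASEP. For instance, it covers the totally asymmetric Katz--Lebowitz--Spohn gas \cite{KLS} at weak interaction, rare backward or longer jumps, collective moves, and reservoirs which react to the configuration.

For $\alpha,\beta>0$ the process is irreducible. Let $\mu_N$ be its stationary distribution, and let the \textbf{current} $J_N$ be the mean net number of particles entering on the left per unit time under $\mu_N$. The \textbf{mixing time} is
\[
\tmix:=\inf\Big\{t\geq0\colon \max_{\eta}\|\P(\eta_t\in\cdot\mid\eta_0=\eta)-\mu_N\|_{\textup{TV}}\leq\tfrac14\Big\}\, .
\]
We write $|\eta|$ for the number of particles in $\eta$.

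\subsection{Main results}

Throughout, we fix $r$ and arbitrary numbers $0<\alpha_1<\alpha_0<\rho<\frac12$. There exists $\varepsilon_0=\varepsilon_0(r,\alpha_1,\alpha_0,\rho)>0$ such that the following three theorems hold whenever
\begin{equation}\label{eq:assumption}
\alpha,\beta\in[\alpha_1,\alpha_0]\quad\text{and}\quad\|\q\|\leq\varepsilon_0\, .
\end{equation}

\subsubsection{The half-line currents and the coexistence curve}

The \textbf{half-line process} lives on $\{0,1\}^{\N}$ and has the same rates in the bulk and at the left boundary.

\begin{theorem}\label{thm:half}
Started from the empty configuration, the half-line process converges in law to a stationary measure $\mu_L$. The net number of particles which have entered by time $t$, divided by $t$, converges almost surely to a constant $J_L=J_L(\alpha,\q)$. The functions $J_L$ and $\partial_\alpha J_L$ are jointly continuous, $\partial_\alpha J_L>0$, and $J_L(\alpha,0)=\alpha(1-\alpha)$.
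\end{theorem}

Reflecting the segment and exchanging particles with empty sites maps our class of models to itself and exchanges the two boundaries. We refer to this as \textbf{symmetry}. It gives a measure $\mu_R$ and a current $J_R=J_R(\beta,\q)$ for the process on a half-line ending at the right boundary, started with all sites occupied. By Theorem \ref{thm:half}, the \textbf{coexistence curve}
\[
\big\{(\alpha,\beta)\in[\alpha_1,\alpha_0]^2\colon J_L(\alpha,\q)=J_R(\beta,\q)\big\}
\]
is the graph of an increasing $C^1$ function on an interval. It converges to the diagonal as $\|\q\|\to0$.

\subsubsection{The low and high density phase}

We call $J_L<J_R$ the \textbf{low density phase} and $J_L>J_R$ the \textbf{high density phase}.

\begin{theorem}\label{thm:phase}
We have $\lim_{N\to\infty}J_N=\min(J_L,J_R)$. In the low density phase,
\[
\lim_{N\to\infty}\mu_N(|\eta|\leq\rho N)=1\, ,
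\]
and the total-variation distance between the marginals of $\mu_N$ and $\mu_L$ on the first $\lfloor(1-2\rho)N\rfloor$ sites tends to $0$. In the high density phase, $\mu_N(|\eta|\geq(1-\rho)N)\to1$, and the same holds for $\mu_R$ and the last $\lfloor(1-2\rho)N\rfloor$ sites.
\end{theorem}

Hence the limiting current has a kink on the coexistence curve, and the density jumps by at least $1-2\rho$. The smallness condition \eqref{eq:assumption} does not depend on $|J_L-J_R|$, so the theorem applies arbitrarily close to the curve.

\subsubsection{Mixing times}

\begin{theorem}\label{thm:mix}
There are constants $c,C>0$, depending on the rates, such that for all $N$ large enough
\begin{align}
cN\leq\tmix\leq CN &\qquad\text{if } J_L\neq J_R\, ,\label{eq:linear}\\
\tmix\geq cN^2&\qquad\text{if } J_L=J_R\, .\label{eq:quadratic}
\end{align}
\end{theorem}

\subsection{Open problems}

We prove no upper bound matching \eqref{eq:quadratic}. Domain wall theory suggests that the wall diffuses on the coexistence curve.

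\begin{conjecture}
If $J_L=J_R$, then $\tmix$ is of order $N^2$.
\end{conjecture}

Our results concern the square $\alpha,\beta<\frac12$, which contains the first-order line of the TASEP. They say nothing about the maximal current phase. They also do not construct a flux function for the bulk dynamics.

\begin{question}
Does $|\eta|/N$ converge under $\mu_N$ when $J_L\neq J_R$, and is there cutoff? Does $J_N$ converge for all $\alpha,\beta>0$?
\end{question}

\subsection{Related work}

The stationary distribution of the open TASEP was determined in \cite{DEHP,SD}, following Liggett \cite{L75}. We refer to \cite{BE} for a survey, and to \cite{SY} for recent sharp approximations for the asymmetric simple exclusion process (ASEP). The closest result beyond solvable models is the hydrostatic limit of Bahadoran \cite{Bah} mentioned above. General finite-range boundary mechanisms were introduced by Gro{\ss}kinsky \cite{Gro}. Sonigo \cite{Son} studied attractive ones on the half-line, with an unperturbed bulk. For interacting gases with general reservoirs, the extremal principle in terms of nominal reservoir densities can fail \cite{DME}. This is one reason to formulate the transition in terms of $J_L$ and $J_R$.

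For the open ASEP, Gantert, Nestoridi and Schmid \cite{GNS} proved linear mixing in the low and high density phase. They use a difference of two currents to remove all disagreements in a monotone coupling. We compare two currents for the same purpose in Section \ref{sec:mixing}, but without monotonicity. For the TASEP, Elboim and Schmid \cite{ES} proved cutoff in these phases and a mixing time of order $N^2$ on the coexistence line, using last passage percolation. Stability under small non-monotone perturbations is known for Glauber dynamics in a regime where disagreements die out exponentially fast \cite{CDR}. Here the conservation law rules out this mechanism, since a surplus particle can only disappear at a boundary.

Our paths extend the backward paths of the TASEP height function \cite{BF,FN}, which are a pathwise form of Sepp\"al\"ainen's variational formula \cite{Sep}. Other substitutes for geodesics in non-integrable exclusion processes are studied in \cite{FL}. The point of our construction is that a \emph{disagreement} between two perturbed processes also follows such a path, at a bounded cost per perturbative event.

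\subsection{Outline of the paper}

Section \ref{sec:prelim} introduces the paths and the two estimates in which the smallness of $\q$ enters. In Section \ref{sec:half}, we construct regeneration times and prove Theorem \ref{thm:half}. In Section \ref{sec:coex}, we show that a boundary produces its half-line current unless the total mass is extreme, and we deduce \eqref{eq:quadratic}. Without monotonicity, the wrong phase might stick to a boundary. We exclude this in Section \ref{sec:phase} and prove Theorem \ref{thm:phase}. Section \ref{sec:mixing} contains the proof of \eqref{eq:linear}.

\section{Preliminaries on the perturbed TASEP}\label{sec:prelim}

Fix $m$ with $1-2\rho<m<1-2\alpha_0$. Then we can choose $\Lambda,\kappa>0$ with
\begin{equation}\label{eq:constants}
2\alpha_0(1-\alpha_0)<\Lambda\quad\text{and}\quad\Lambda+3\kappa=\tfrac12(1-m^2)\, .
\end{equation}
A small $\varepsilon\in(0,\frac12)$ is fixed in Lemmas \ref{lem:paths} and \ref{lem:inflow}, and we assume $\|\q\|\leq\varepsilon$. Constants $c,C>0$ may change from line to line. Up to Section \ref{sec:coex}, they depend only on $r,\alpha_1,\alpha_0,\rho$. We always take $N$ large.

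\subsection{The canonical coupling and height functions}

We label by $x\in\Z$ the bond between the sites $x$ and $x+1$. In the \textbf{canonical coupling}, all processes are driven by the following independent Poisson clocks, which run for all real times and carry independent uniform marks.
\begin{itemize}
\item Each bond has a \textbf{jump clock} of rate $1$, which triggers jump attempts across it.
\item Each $z\in\Z$ has a \textbf{window clock} of rate $\varepsilon$, which triggers the moves $q(\eta|_z,\cdot)$. The bonds of this window are $z,\dots,z+r$, and $z+1,\dots,z+r-1$ are its \textbf{inner bonds}.
\item The \textbf{left clock} is the union of a rate $\alpha$ clock for entry attempts and a rate $\varepsilon$ clock for the moves $q_L$. The \textbf{right clock} is defined analogously.
\end{itemize}
Jump and window clocks which involve sites outside the state space have no effect.

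The \textbf{height function} $h(x,t)$ is defined on bonds, up to an additive constant, by two rules. First, $h(x,t)-h(x-1,t)=1-2\eta_t(x)$. Second, $h(0,\cdot)$ increases by twice the net number of particles entering on the left. We identify a process with its height function. On the segment we set
\[
\Delta_t:=h(N,t)-h(0,t)=N-2|\eta_t|,\qquad B_L:=\{0,\dots,r\},\qquad B_R:=\{N-r,\dots,N\}\, .
\]
A ring of the jump clock of $x\in\{1,\dots,N-1\}$ acts by
\begin{equation}\label{eq:update}
h(x)\mapsto\min(h(x-1),h(x+1))+1\, ,
\end{equation}
and an entry attempt acts by $h(0)\mapsto h(1)+1$. A window clock only changes the heights at its inner bonds, as a function of the mark and the heights at its bonds. The left clock only changes heights on $B_L$, as a function of the mark and these heights. Each change is at most $2r$. Symmetry acts by $h(x)\mapsto h(N-x)$, so every statement below has a mirrored version.

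\subsection{Backward paths}

A \textbf{path} from $(y,u)$ to $(x,t)$ is a right-continuous step function $\gamma\colon[u,t]\to\Z$ with $\gamma_u=y$ and $\gamma_t=x$, such that for all $v\in(u,t]$ the following holds.
\begin{itemize}
\item If the jump clock of $\gamma_v$ rings at time $v$, then $|\gamma_{v-}-\gamma_v|=1$. This is a \textbf{step}.
\item If a window with inner bond $\gamma_v$ rings at time $v$, then $\gamma_{v-}$ is a bond of this window. This is a \textbf{switch}, even if $\gamma_{v-}=\gamma_v$.
\item Otherwise $\gamma_{v-}=\gamma_v$.
\end{itemize}
The \textbf{weight} of $\gamma$ is $w(\gamma):=\#\text{steps}-2r\cdot\#\text{switches}$. It is additive under concatenation. For a function $F$, we call $\gamma$ an \textbf{$F$-path} if
\[
F(\gamma_{v'},v')-F(\gamma_v,v)\geq w(\gamma|_{[v,v']})\quad\text{for all }u\leq v\leq v'\leq t\, .
\]

\begin{lemma}\label{lem:trace}
Let $h$ and $g$ be processes on the segment or the half-line which use the same jump and window clocks during $[s,t]$, and let $F=\min(h,g)$.
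\begin{enumerate}
\item[(a)] Every $(x,t)$ is the end of an $h$-path which starts at time $s$, in $B_L$ or in $B_R$.
\item[(b)] If $h(x,t)\neq g(x,t)$, then $(x,t)$ is the end of an $F$-path along which $h\neq g$, and which starts at time $s$, in $B_L$ or in $B_R$.
\item[(c)] Suppose in (b) that $h$ and $g$ share the left clock, that $h(0,\cdot)=g(0,\cdot)$ on $[s,t]$, and that $h=g$ on $B_L$ whenever the left clock rings in $(s,t]$. Then the path can be chosen to start at time $s$ or in $B_R$.
\end{enumerate}
If only half-line processes are involved, the case $B_R$ does not occur.
\end{lemma}

\begin{proof}
We construct the path backwards in time and stop when it enters $B_L\cup B_R$. Between steps and switches, the heights at its position are constant. In (a), we step to a neighbor attaining the minimum in \eqref{eq:update}, so that $h$ drops by exactly $1$. At a switch we stay put, and $h$ changes by at most $2r$.

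For (b), suppose that the path is at $(x',v)$, where, say, $h<g$. At a step, let $y$ be a neighbor of $x'$ minimizing $h(\cdot,v-)$. By \eqref{eq:update},
\[
h(y,v-)=h(x',v)-1<g(x',v)-1\leq g(y,v-)\, .
\]
Thus $h\neq g$ at $(y,v-)$, and $F$ drops by exactly $1$. At a switch in the window $z$, the processes must differ at time $v-$ at some bond $y$ of the window, as otherwise they would agree at $(x',v)$. We move to $y$. Since $F$ is $1$-Lipschitz in space and the heights at $z$ do not change,
\[
F(x',v)\geq F(z,v)-r=F(z,v-)-r\geq F(y,v-)-2r\, .
\]
In (c), a path along which $h\neq g$ never visits $0$, and it is not in $B_L$ when the left clock rings. So the construction can be continued inside $B_L$. At rings of windows without effect we stay put.
\end{proof}

\subsection{Estimates on paths and currents}

The next two lemmas say that heights grow faster along any path than they can at a boundary. Their proofs are given in the appendix.

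\begin{lemma}\label{lem:paths}
For $\varepsilon$ small enough, the following holds for all $x,j\in\Z$, $n\in\N_0$ and $k\geq0$. With probability at least $1-Ce^{-c(n+k)}$, every path $\gamma$ with endpoints $(x,t)$ and $(y,u)$, in either order, with $t\in[j,j+1]$ and $|t-u|\in[n,n+1]$ satisfies
\begin{equation}\label{eq:K1}
w(\gamma)\geq(\Lambda+\kappa)|t-u|+m|x-y|-k\quad\text{and}\quad|x-y|\leq7|t-u|+k\, .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:inflow}
For $\varepsilon$ small enough, there are $b\in\N$ and random variables $Z(u,t)$, determined by the clocks during $[u-b,t+b]$, with the following properties. Every process on the half-line or on a large segment satisfies $h(0,t)-h(0,u)\leq Z(u,t)$. Deleting rings of the left clock does not increase $Z$. With probability at least $1-Ce^{-c(n+k)}$, all $t\in[j,j+1]$ and $u$ with $t-u\in[n,n+1]$ satisfy
\begin{equation}\label{eq:K2}
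Z(u,t)\leq\Lambda(t-u)+k\quad\text{and}\quad\#\{\text{left rings in }(u,t]\}\leq2(t-u)+k\, .
\end{equation}
\end{lemma}

For $t\in[j,j+1)$, let $K(x,t)$ be the smallest $k\geq r$ such that \eqref{eq:K1} holds for all paths with an endpoint in $\{x\}\times[j,j+1]$. Let $K^L_t$ be the smallest $k\geq\max_{x\in B_L}K(x,t)$ such that \eqref{eq:K2} holds for all time intervals ending in $[j,j+1]$. Define $K^R_t$ by symmetry. These variables depend only on the clocks, and they have uniform exponential tails.

We will often use the following consequence of \eqref{eq:K1} and \eqref{eq:K2}. If $h$ is a process and $\gamma$ is a path from time $u$ to a point of $B_L\times\{t\}$, then
\begin{equation}\label{eq:return}
h(0,u)+w(\gamma)\leq h(0,t)+D\quad\Longrightarrow\quad\kappa(t-u)\leq D+2K^L_t\, .
\end{equation}

\section{The perturbed TASEP on the half-line}\label{sec:half}

\subsection{Regeneration times}

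Let $g^s$ be the half-line process started from the empty configuration at time $s$. Let $h$ be any process with the same clocks, started at a time $t_0\leq s$. We normalize $g^s(0,s)=h(0,s)$, so that $g^s(\cdot,s)\geq h(\cdot,s)$. Suppose that the left clock is silent during $(s,s+\ell]$, and define the \textbf{failure time}
\[
\tau:=\inf\{t\geq s+\ell\colon h(x,t)\neq g^s(x,t)\text{ for some }x\in B_L\}\, .
\]
If two processes agree on $B_L$ before a ring of the left clock, they also agree there after it. Hence $h(0,\cdot)=g^s(0,\cdot)$ on $[s,\tau]$, and Lemma \ref{lem:trace}(c) applies up to time $\tau$.

\begin{lemma}\label{lem:failure}
There is a constant $C_1$, not depending on $\ell$, such that if $\tau<\infty$, some path $\gamma$ ending in $B_L\times\{\tau\}$ and starting at time $s$, or in $B_R$ after time $s$, satisfies
\begin{equation}\label{eq:failure}
h(\gamma_v,v)+w(\gamma|_{[v,\tau]})\leq h(0,\tau)+C_1K^L_\tau\quad\text{for all }v\, .
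\end{equation}
\end{lemma}

\begin{proof}
Write $g=g^s$ and $K=K^L_\tau$. Lemma \ref{lem:trace}(c) gives a path along which $F=\min(h,g)$ satisfies $F(\gamma_v,v)+w(\gamma|_{[v,\tau]})\leq h(0,\tau)+r$. It remains to bound $h-F$ at the points $(\gamma_v,v)$ where $F=g$.

Such a point is the end of a $g$-path starting at some $(y,u)$ with $y\in B_L$ or $u=s$. In both cases, $g(y,u)\geq g(0,u)-r$. We concatenate this path with $\gamma|_{[v,\tau]}$ and apply \eqref{eq:return} to $g$ with $D=2r$. This gives $\tau-v\leq4K/\kappa$, and so $\gamma_v\leq CK$ by \eqref{eq:K1}. Since $h$ and $g$ agree at $0$, we get $h-g\leq2\gamma_v\leq CK$ at this point.
\end{proof}

We call $\sigma\in\Z$ a (left) \textbf{regeneration time} if the left clock is silent during $(\sigma,\sigma+\ell_0]$ and
\begin{equation}\label{eq:regen}
K^L_t\leq\frac{\kappa(t-\sigma)}{C_1+4}\quad\text{for all }t\geq\sigma+\ell_0\, .
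\end{equation}
Here $\ell_0\geq1$ is a constant for which \eqref{eq:regen} has probability at least $\frac12$. Failure times for $\sigma$ are defined with $s=\sigma$ and $\ell=\ell_0$.

\begin{lemma}\label{lem:regen}
Let $\sigma\geq t_0$ be a regeneration time with $\tau<\infty$. Then a path ending in $B_L\times\{\tau\}$ and satisfying \eqref{eq:failure} can be chosen to start in $B_R$, or at a point $(y,t_0)$ with $h(y,t_0)<h(0,t_0)$.
\end{lemma}

\begin{proof}
If the path from Lemma \ref{lem:failure} starts at time $\sigma$, we extend it backwards by an $h$-path, using Lemma \ref{lem:trace}(a) on $[t_0,\sigma]$. This preserves \eqref{eq:failure}. Suppose that it then starts at $(y,u)$ with $h(y,u)\geq h(0,u)-r$, which is the case if $y\in B_L$. As $u\leq\sigma$, \eqref{eq:return} gives $\kappa(\tau-\sigma)\leq(C_1+3)K^L_\tau$. This contradicts \eqref{eq:regen}.
\end{proof}

\begin{lemma}\label{lem:gaps}
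A given interval of length $n$ contains a regeneration time with probability at least $1-Ce^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
Conditioning on silence amounts to deleting rings, which does not increase $K^L$. So each $\sigma$ is a regeneration time with probability at least $e^{-\ell_0}/2$. Call $\sigma$ $j$-good if it satisfies the definition when we only test \eqref{eq:regen} for $t\leq\sigma+j$, and only use paths and time intervals of duration at most $j$ in $K^L_t$. Regeneration times are $j$-good. By Lemmas \ref{lem:paths} and \ref{lem:inflow}, the two events differ with probability at most $Ce^{-cj}$. Being $j$-good depends only on the clocks within time $Cj$ of $\sigma$. We take $j=\lceil\sqrt n\rceil$ and use $c\sqrt n$ independent trials.
\end{proof}

\subsection{The stationary process and its current}

\begin{lemma}\label{lem:coalesce}
Let $\sigma$ be a regeneration time and $s\leq\sigma$. For all $t\geq\sigma+\ell_0$, the processes $g^s$ and $g^\sigma$ agree at time $t$ on $B_L$, and at all bonds $x$ with
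\[
x+K(x,t)+2K^L_t<\kappa(t-\sigma)\, .
\]
\end{lemma}

\begin{proof}
Since $g^s(\cdot,s)$ is increasing, Lemma \ref{lem:regen} shows that the failure time of $g^s$ is infinite. A disagreement at $(x,t)$ is thus traced back to time $\sigma$ by Lemma \ref{lem:trace}(c), and there $F=g^s$. We continue with a $g^s$-path to a point $(y,u)$ with $g^s(y,u)\geq g^s(0,u)-r$. Then
\[
g^s(0,t)+x\geq F(x,t)\geq g^s(0,u)-r+(\Lambda+\kappa)(t-u)-K(x,t)\, .
\]
By \eqref{eq:K2} and $u\leq\sigma$, this gives $\kappa(t-\sigma)\leq x+K(x,t)+2K^L_t$.
\end{proof}

Consequently, the configuration of $g^s$ stabilizes almost surely on every bounded space-time region as $s\to-\infty$. The limit $(\xi_t)_{t\in\mathbb R}$ is a stationary half-line process and an adapted function of the clocks. Let $\mu_L$ be the law of $\xi_0$, and let $S_L(t)$ be the height of $\xi$ at the bond $0$, with $S_L(0)=0$. For any regeneration time $\sigma$ and any process $h$ with failure time $\tau$, we have
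\begin{equation}\label{eq:sameinflow}
h(0,t)-h(0,\sigma)=S_L(t)-S_L(\sigma)\quad\text{for all }t\in[\sigma,\tau]\, .
\end{equation}
Set $\lambda_L:=\E[S_L(1)]$ and $J_L:=\lambda_L/2$. Define $S_R$ and $\lambda_R=2J_R$ by symmetry.

\begin{proof}[Proof of Theorem \ref{thm:half}]
The convergence to $\mu_L$ is immediate from the construction. By the ergodic theorem, $S_L(t)/t\to\lambda_L$ almost surely. By \eqref{eq:sameinflow}, the same holds for $g^0(0,t)/t$. In particular $0\leq\lambda_L\leq\Lambda$.

Let $X_n:=g^{-n}(0,1)-g^{-n}(0,0)$. It equals $S_L(1)$ if $[-n,0]$ contains a regeneration time, and both variables are bounded by $2r$ times a Poisson variable. So, uniformly in the rates,
\begin{equation}\label{eq:L2}
\|X_n-S_L(1)\|_2\leq Ce^{-c\sqrt n}\, .
\end{equation}
Let $\Pi_n$ be the number of entry attempts during $(-n,1]$. Differentiating the Poisson density gives
\[
\partial_\alpha\E[X_j]=\alpha^{-1}\,\E\big[X_j\,(\Pi_n-\alpha(n+1))\big]\quad\text{for all }j\leq n\, .
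\]
Both $\E[X_n]$ and this derivative are jointly continuous in $(\alpha,\q)$, as $X_n$ almost surely depends on finitely many rings and marks. By \eqref{eq:L2} and the Cauchy--Schwarz inequality, $|\partial_\alpha\E[X_{n+1}-X_n]|\leq C\sqrt{n+2}\,e^{-c\sqrt n}$. Hence $\E[X_n]$ and its derivative converge uniformly, and $J_L$ and $\partial_\alpha J_L$ are jointly continuous. For $\q=0$, we have $J_L=\alpha(1-\alpha)$ by \cite{L75}, see also \cite[Lemma 5.1]{GNS}. By compactness, $\partial_\alpha J_L>0$ on $[\alpha_1,\alpha_0]$ when $\varepsilon_0\leq\varepsilon$ is small enough.
\end{proof}

We also need the following bound on the fluctuations.

\begin{lemma}\label{lem:fluct}
For all $T\geq1$, we have $\E\big[\sup_{0\leq t\leq T}|S_L(t)-\lambda_Lt|^2\big]\leq CT$.
\end{lemma}

\begin{proof}
We use Gordin's decomposition \cite{Gor}. Let $(\mathcal F_t)$ be the filtration of the clocks, and let $Y_i=S_L(i)-S_L(i-1)-\lambda_L$. By \eqref{eq:L2}, $\sum_{i\geq1}\|\E[Y_i\mid\mathcal F_0]\|_2\leq C$. Hence $\psi_j=\sum_{i>j}\E[Y_i\mid\mathcal F_j]$ is stationary in $L^2$, and $S_L(j)-\lambda_Lj+\psi_j$ is a martingale with stationary increments in $L^2$. Now apply Doob's inequality and $\max_{j\leq T}\psi_j^2\leq\sum_{j\leq T}\psi_j^2$. Non-integer times are treated like $\psi$, by counting left rings.
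\end{proof}

\section{Mixing times on the coexistence curve}\label{sec:coex}

From now on, processes on the segment start at time $0$. Let $G_N$ be the event that the following two conditions hold.
\begin{itemize}
\item $K(x,t)$, $K^L_t$ and $K^R_t$ are at most $\sqrt N$ for all $0\leq x\leq N$ and $t\in[0,2N^2]$.
\item Every subinterval of $[0,2N^2]$ of length $\sqrt N$ contains a left and a right regeneration time.
\end{itemize}
Then $\P(G_N)\geq1-Ce^{-cN^{1/4}}$. We set $T_0:=\lceil2/\kappa\rceil N$ and $b_N:=mN-N^{2/3}$.

\begin{lemma}\label{lem:autonomy}
Suppose that $G_N$ holds, and let $h$ be a process on the segment and $[u,t]\subseteq[T_0,N^2]$. If $\Delta\geq-b_N$ on $[u,t]$, then every left regeneration time in $[u,t]$ has a failure time larger than $t$, and
\begin{equation}\label{eq:autoL}
h(0,t)-h(0,u)=S_L(t)-S_L(u)+O(\sqrt N)\, .
\end{equation}
If $\Delta\leq b_N$ on $[u,t]$, then
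\begin{equation}\label{eq:autoR}
h(N,t)-h(N,u)=S_R(t)-S_R(u)+O(\sqrt N)\, .
\end{equation}
If all empty sites of $\eta_0$ lie to the left of all particles, then $T_0$ can be replaced by $0$.
\end{lemma}

\begin{proof}
Suppose that a failure occurs at $\tau\in[u,t]$, and take the path from Lemma \ref{lem:regen}. If it starts in $B_R$ at time $v$, then \eqref{eq:failure} and \eqref{eq:K1} give
\begin{equation}\label{eq:cross}
h(0,\tau)\geq h(N,v)+\Lambda(\tau-v)+mN-C\sqrt N\, .
\end{equation}
Since $h(N,\tau)\leq h(N,v)+\Lambda(\tau-v)+\sqrt N$, we get $\Delta_\tau\leq-mN+C\sqrt N<-b_N$, a contradiction.

Otherwise, the path starts at some $(y,0)$ with $h(0,0)-N\leq h(y,0)<h(0,0)$. Then \eqref{eq:return} yields $\kappa\tau\leq N+C\sqrt N$, which is impossible for $\tau\geq T_0$. For the special initial configurations, $h(y,0)<h(0,0)$ forces $h(y,0)=h(N,0)+N-y$, and we obtain \eqref{eq:cross} with $v=0$.

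Now \eqref{eq:autoL} follows from \eqref{eq:sameinflow} for the first regeneration time after $u$, as boundary heights change by $O(\sqrt N)$ in time $\sqrt N$. We get \eqref{eq:autoR} by symmetry.
\end{proof}

In particular, on $G_N$ and as long as $|\Delta|\leq b_N$ on $[u,t]$,
\begin{equation}\label{eq:band}
\Delta_t-\Delta_u=(S_R-S_L)(t)-(S_R-S_L)(u)+O(\sqrt N)\, .
\end{equation}

\begin{proof}[Proof of \eqref{eq:quadratic}]
Let $\lambda_L=\lambda_R$. Consider two initial configurations with all empty sites to the left of all particles, and with $\Delta_0=\pm mN/2+O(1)$. By Lemma \ref{lem:fluct}, for $c>0$ small, the event $G_N$ and the bound $\sup_{t\leq cN^2}|S_R(t)-S_L(t)|\leq mN/8$ hold together with probability at least $\frac9{10}$. The jumps of $\Delta$ are bounded, so \eqref{eq:band} then shows that $|\Delta_t-\Delta_0|\leq mN/4$ for all $t\leq cN^2$ in both processes. Hence $\Delta$ keeps its initial sign, and the two laws at time $cN^2$ have total-variation distance at least $\frac45$. One of them has distance at least $\frac25$ from $\mu_N$.
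\end{proof}

We record one more consequence of $G_N$.

\begin{lemma}\label{lem:fromright}
Suppose that $G_N$ holds, and that $h$ and $g$ satisfy the assumptions of Lemma \ref{lem:trace}(c) on $[s,t]\subseteq[0,N^2]$, with $h$ on the segment and $t-s\geq3N/\kappa$. Then the path in Lemma \ref{lem:trace}(c) starts in $B_R$.
\end{lemma}

\begin{proof}
If it started at time $s$, then $h(0,t)+N\geq h(0,s)-N+(\Lambda+\kappa)(t-s)-\sqrt N$. This contradicts \eqref{eq:K2}.
\end{proof}

\section{The low and high density phase}\label{sec:phase}

By symmetry, it suffices to study the low density phase. Except where stated otherwise, we assume $4\delta:=\lambda_R-\lambda_L>0$, and constants may depend on $\delta$. For a time horizon $T$ of order $N$, let $G_N'$ be the event that $G_N$ holds and that $|S_L(t)-\lambda_Lt|$ and $|S_R(t)-\lambda_Rt|$ are at most $N^{3/4}$ for all $t\in[0,T]$. By Lemma \ref{lem:fluct}, $\P(G'_N)\to1$.

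\subsection{Escape from the wrong phase}

By \eqref{eq:band}, $\Delta$ has a positive drift as long as $|\Delta|\leq b_N$. The difficulty lies below this range. There, a jam touches the left boundary and might raise the inflow above $J_L$. We show that it cannot do so for long, by comparing the process with a second copy of itself.

\begin{proposition}\label{pro:escape}
There are $p>0$ and $C_2$ such that, for all $N$ large enough and all initial configurations,
\[
\P\big(\Delta_t\geq-mN/2\text{ for some }t\in[T_0,C_2N]\big)\geq p\, .
\]
\end{proposition}

\begin{proof}
Let $T=C_2N$, where $C_2$ is an even integer with $\delta(T/2-T_0)\geq3N$. Let $h$ be the process, $A(t):=h(0,t)$, and let $E$ be the event that $\Delta<-mN/2$ on $[T_0,T]$. We may assume $\P(E)\geq\frac12$. On $E\cap G_N'$, \eqref{eq:autoR} gives for $T_0\leq u\leq t\leq T$
\begin{equation}\label{eq:outflow}
h(N,t)-h(N,u)=\lambda_R(t-u)+o(N),\qquad|A(t)-A(u)-\lambda_R(t-u)|\leq2N\, .
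\end{equation}

\emph{Step 1: A time after which the inflow of $h$ stays large.}
Let $B(t)=A(t)-(\lambda_L+3\delta)t$, and let $M(s)$ be the minimum of $B$ over the integers in $[s,T]$. Call an integer $s$ a ladder time if $M(s)=B(s)$. By \eqref{eq:outflow}, $M(T/2)-M(T_0)\geq N$ on $E\cap G_N'$. The increment $M(s+1)-M(s)$ vanishes unless $s$ is a ladder time, in which case it is at most $2r$ times the number of left rings in $(s,s+1]$. We take expectations and apply the Cauchy--Schwarz inequality. This gives $p_0>0$, independent of $N$ and $\eta_0$, and a deterministic $s\in[T_0,T/2]$ with
\[
\P(E\cap G_N'\cap\{s\text{ is a ladder time}\})\geq2p_0\, .
\]
We interpolate between integer times by counting left rings. For a large constant $k$, the event $\mathcal A$ that $E\cap G_N'$ holds and
\begin{equation}\label{eq:ladder}
A(t)\geq A(s)+(\lambda_L+2\delta)(t-s)-k\quad\text{for all }t\in[s,T]
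\end{equation}
then has probability at least $p_0$.

\emph{Step 2: A second copy.}
Let $f$ agree with $h$ up to time $s$. Afterwards, $f$ uses an independent left clock, and the same jump, window and right clocks as $h$. So $f$ has the same law as $h$. Let $g=g^s$ use the clocks of $f$, and set $S(t):=g(0,t)$. In the rest of this proof, $K^L$ refers to the clocks of $f$.

Let $\mathbb Q$ be the law conditioned on the new left clock being silent during $(s,s+\ell]$. Then $\mathbb Q(\mathcal A)=\P(\mathcal A)$. For a small constant $\theta$, fixed in Step 4, let $\mathcal B$ be the event that the clocks of $f$ satisfy $G_N$, that $K^L_t\leq\theta(t-s)$ for all $t\geq s+\ell$, and that
\begin{equation}\label{eq:slow}
S(t)\leq A(s)+(\lambda_L+\delta)(t-s)+k\quad\text{for all }t\geq s\, .
\end{equation}
Under $\mathbb Q$, the process $g$ stays empty until time $s+\ell$ and then evolves like $g^0$. Moreover, the conditioning does not increase $K^L$. We choose first $k$, then $\ell$ and then $N$ large, using Theorem \ref{thm:half} and the exponential tails of $K^L$, to get $\mathbb Q(\mathcal B)\geq1-p_0/2$. On $\mathcal A\cap\mathcal B$, we have
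\begin{equation}\label{eq:margin}
A(t)-S(t)\geq\delta(t-s)-2k\quad\text{for all }t\in[s,T]\, .
\end{equation}

We claim that on $\mathcal A\cap\mathcal B$, the process $f$ reaches $\Delta^f\geq-mN/2$ during $[s,T]$. This proves the proposition with $p=e^{-\ell}p_0/2$. Suppose for a contradiction that $\Delta^f<-mN/2$ on $[s,T]$.

\emph{Step 3: We have $f=h$ on $B_R\times[s,T]$.}
Otherwise, let $t$ be the first time of a disagreement in $B_R$. As $f=h$ at time $s$, the mirrored Lemma \ref{lem:trace}(c) gives a $\min(f,h)$-path from $B_L\times\{u\}$ to $B_R\times\{t\}$ for some $u\geq s$. Let $\tilde h\in\{f,h\}$ attain the minimum at its start. Then
\[
\tilde h(N,t)\geq\tilde h(0,u)+\Lambda(t-u)+mN-C\sqrt N\geq\tilde h(0,t)+mN-C\sqrt N\, .
\]
This is impossible, since $\Delta<0$ in both processes.

\emph{Step 4: The failure time $\tau$ of $f$ with respect to $g$ exceeds $T$.}
Suppose that $\tau\leq T$, write $K=K^L_\tau$, and recall that $f(0,\cdot)=S$ on $[s,\tau]$. We show that
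\begin{equation}\label{eq:goal}
\delta(\tau-s)\leq C(K+k)\, ,
\end{equation}
where $C$ does not depend on $\theta,k,\ell$. Since $K\leq\theta(\tau-s)$ and $\tau-s\geq\ell$, this is a contradiction for $\theta=\delta/(2C)$ and $\ell>2Ck/\delta$.

Let $\gamma$ be the path from Lemma \ref{lem:failure} for $f$. By Step 3, we have $h=f$ at its start. If $h\leq f$ at its end, then $A(\tau)-S(\tau)\leq2r$, and \eqref{eq:goal} follows from \eqref{eq:margin}. Otherwise, since $h-f$ has jumps of size at most $6r$ along $\gamma$, there is a point $(z,v)$ on $\gamma$ with
\[
0<h(z,v)-f(z,v)\leq6r\, .
\]
We apply Lemma \ref{lem:trace}(b) to $f$ and $h$ at $(z,v)$. The resulting path $\gamma'$ can start neither at time $s$ nor in $B_R$. So it starts in $B_L$ at some time $u\geq s$. By \eqref{eq:margin},
\[
f(z,v)\geq\min(S(u),A(u))-r+w(\gamma')\geq S(u)-2k-r+w(\gamma')\, .
\]
We add \eqref{eq:failure} for $f$ at time $v$, and apply \eqref{eq:return} to the concatenation of $\gamma'$ and $\gamma|_{[v,\tau]}$. This gives $\tau-v\leq\tau-u\leq C(K+k)$, and then $z\leq C(K+k)$ by \eqref{eq:K1}. Therefore
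\[
A(v)-S(v)\leq h(z,v)-f(z,v)+2z\leq C(K+k)\, .
\]
Now \eqref{eq:margin} at time $v$ yields \eqref{eq:goal}.

\emph{Step 5: Conclusion.}
By Steps 3 and 4, we have $f(N,\cdot)=h(N,\cdot)$ and $f(0,\cdot)=S$ on $[s,T]$. So \eqref{eq:outflow} and \eqref{eq:slow} give
\[
\Delta^f_T-\Delta^f_s\geq3\delta(T-s)-o(N)>2N\, .
\]
This contradicts $|\Delta^f|\leq N$.
\end{proof}

\begin{corollary}\label{cor:LD}
For every $\zeta>0$, there is an integer $C_3\geq T_0/N$ such that for every $C_4>C_3$, all $N$ large enough and all initial configurations,
\[
\P\big(\Delta_t\geq mN-N^{4/5}\text{ for all }t\in[C_3N,C_4N]\big)\geq1-\zeta\, .
\]
\end{corollary}

\begin{proof}
By Proposition \ref{pro:escape} and the Markov property, with probability at least $1-(1-p)^j$ we have $\Delta\geq-mN/2$ at some time in $[T_0,jC_2N]$. On $G'_N$, \eqref{eq:band} reads
\[
\Delta_t-\Delta_u=4\delta(t-u)+O(N^{3/4})
\]
as long as $|\Delta|\leq b_N$. Hence $\Delta$ does not reach $-b_N$ afterwards, and it exceeds $b_N$ within a further time $N/\delta$. From then on, it stays above $b_N-O(N^{3/4})$. Choose $j$ with $(1-p)^j<\zeta$.
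\end{proof}

\subsection{The stationary distribution}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Let $h$ start from $\mu_N$. In the low density phase, Corollary \ref{cor:LD} gives $\mu_N(\Delta\geq mN-N^{4/5})\to1$. As $m>1-2\rho$, this proves the bound on $|\eta|$.

Next, we compare $\mu_N$ with $\mu_L$. Fix $\zeta>0$, let $t=C_4N$ with $C_4\geq C_3+4/\kappa$, and suppose that $G_N$ and the event in Corollary \ref{cor:LD} hold. Let $\sigma$ be the first regeneration time after $C_3N$, and let $g=g^\sigma$. By Lemma \ref{lem:coalesce}, the configuration of $g$ at time $t$ agrees with $\xi_t$ on the first $N$ sites. By Lemma \ref{lem:autonomy}, $h$ does not fail up to time $t$.

Suppose that $h(x,t)\neq g(x,t)$. By Lemma \ref{lem:fromright}, a $\min(h,g)$-path leads from some $(y,u)$ with $y\in B_R$ to $(x,t)$. We claim that
\begin{equation}\label{eq:start}
\min(h,g)(y,u)\geq h(0,u)+mN-CN^{4/5}\, .
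\end{equation}
For $h$, this is the bound on $\Delta_u$. For $g$, take a $g$-path to $(y,u)$. It starts in $B_L$ or at time $\sigma$, hence at a point $(y',u')$ with $g(y',u')\geq g(0,u')+my'-2r$. Then \eqref{eq:start} follows from \eqref{eq:K1} and \eqref{eq:K2}. Using these two bounds once more,
\[
h(0,t)+x\geq\min(h,g)(x,t)\geq h(0,t)+mN+m(N-x)-CN^{4/5}\, .
\]
Thus $(1+m)x\geq2mN-CN^{4/5}$, and so $x>mN$. Hence $\eta_t$ and $\xi_t$ agree on the first $\lfloor mN\rfloor$ sites with probability at least $1-\zeta-o(1)$, and $\zeta$ was arbitrary.

It remains to identify the current. Here we allow all values of $\lambda_L$ and $\lambda_R$. Let $\varphi$ be a smooth function with $0\leq\varphi'\leq1$, such that $\varphi'=1$ on $[-1,-m/2]$ and $\varphi'=0$ on $[m/2,1]$. Set
\[
Q_t:=h(0,t)+N\varphi(\Delta_t/N)\, .
\]
Consider the time interval $I=[T_0,T_0+t]$ with $t=N^{3/4}$. Write $\nabla$ for the increment over $I$, and let $\phi=\varphi'(\Delta_{T_0}/N)$. On $G_N$, the process $\Delta$ changes by $O(t)$ during $I$. Thus \eqref{eq:autoL} applies if $\phi<1$, and \eqref{eq:autoR} applies if $\phi>0$. A Taylor expansion gives
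\[
\nabla Q=(1-\phi)\nabla h(0,\cdot)+\phi\nabla h(N,\cdot)+O(t^2/N)=(1-\phi)\nabla S_L+\phi\nabla S_R+O(\sqrt N)\, .
\]
By stationarity, $\E[\nabla Q]=2J_Nt$. All increments are bounded by a constant times the number of boundary rings, so the complement of $G_N$ is negligible. With Lemma \ref{lem:fluct}, we get
\[
2J_N=(1-\E[\phi])\lambda_L+\E[\phi]\lambda_R+o(1)\, .
\]
This settles the case $\lambda_L=\lambda_R$. In the low density phase $\E[\phi]\to0$, and in the high density phase $\E[\phi]\to1$.
\end{proof}

\section{Mixing times in the low and high density phase}\label{sec:mixing}

Again we assume $4\delta=\lambda_R-\lambda_L>0$. The lower bound in \eqref{eq:linear} follows by starting with all sites occupied. Indeed, each boundary ring removes at most $r$ particles, while $\mu_N(|\eta|\leq\rho N)\to1$. For the upper bound, we must remove the disagreements near the exit, where they can still be created. We show that far-reaching disagreements force an outflow at rate $\lambda_R$, which the entrance cannot sustain.

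\begin{proposition}\label{pro:confine}
There are constants $p_1>0$, $k_1$ and $C_4$ with the following property. For all $N$ large enough and any two initial configurations, there is a deterministic $t\leq C_4N$ at which the canonically coupled processes agree on $\{1,\dots,N-k_1\}$ with probability at least $p_1$.
\end{proposition}

\begin{proof}
Let $h$ and $h'$ be the two processes. Take $C_3$ from Corollary \ref{cor:LD} with $\zeta=\frac18$, and let $T=C_4N$ for an even integer $C_4\geq2C_3+8/\kappa+10/\delta$. Let $H$ be the event that $G'_N$ holds and that $\Delta\geq0$ on $[C_3N,T]$ in both processes. Then $\P(H)\geq\frac12$.

On $H$, let $\sigma$ be the first left regeneration time after $C_3N$, and normalize $h(0,\sigma)=h'(0,\sigma)$. By Lemma \ref{lem:autonomy}, neither process fails up to time $T$. So $h$ and $h'$ satisfy the assumptions of Lemma \ref{lem:trace}(c) on $[\sigma,T]$. Let $F=\min(h,h')$ and $R(v):=F(N,v)$. By \eqref{eq:sameinflow},
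\[
|R(v)-R(\sigma)-\lambda_L(v-\sigma)|\leq2N\quad\text{for all }v\in[\sigma,T]\, .
\]

\emph{Step 1: A time before which the outflow has been small.}
Call an integer $t\in[T/2,T]$ a record time if
\begin{equation}\label{eq:record}
R(t)-R(u)\leq(\lambda_L+\delta)(t-u)\quad\text{for all integers }u\in[\sigma,t]\, .
\end{equation}
On $H$, the running minimum of $R(v)-(\lambda_L+\delta)v$ over the integers $v\geq\sigma$ drops by at least $N$ between $T/2$ and $T$. It only drops at record times, and by at most $1$ plus $2r$ times the number of right rings in the preceding unit of time. As in the proof of Proposition \ref{pro:escape}, we find $p_1>0$ and a deterministic $t$ with $\P(H\cap\{t\text{ is a record time}\})\geq2p_1$.

Let $e(v):=k+\theta(t-v)$, where $\theta>0$ is fixed at the end of the proof. Consider the event that for all $v\leq t$,
\begin{itemize}
\item $K^R_v\leq e(v)$,
\item $|S_R(t)-S_R(v)-\lambda_R(t-v)|\leq e(v)$,
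\item the interval $[v,v+e(v)]$ contains a right regeneration time.
\end{itemize}
By the exponential tails of $K^R$, the ergodic theorem and Lemma \ref{lem:gaps}, it has probability at least $1-p_1$ for a large constant $k$. We work on the intersection of this event with $H$ and the event that $t$ is a record time. This intersection has probability at least $p_1$.

\emph{Step 2: A disagreement forces a large outflow.}
Suppose that $h(x,t)\neq h'(x,t)$. By Lemma \ref{lem:fromright}, there is an $F$-path $\gamma$ from $B_R\times\{u\}$ to $(x,t)$ for some $u\geq\sigma$. We claim that
\begin{equation}\label{eq:large}
R(t)\geq R(u)+\lambda_R(t-u)-Ce(u)\, ,
\end{equation}
where $C$ does not depend on $k$ or $\theta$. Assume without loss of generality that $R(t)=h(N,t)$. Let $\tau$ be the last time in $[u,t]$ which is a failure time of $h$ for some non-negative right regeneration time, and set $\tau=u$ if there is none. The first right regeneration time $\sigma'\geq\tau$ is at most $\tau+e(\tau)$, and its failure time exceeds $t$. We use the mirrored version of \eqref{eq:sameinflow} after $\sigma'$, and count right rings during $(\tau,\min(\sigma',t)]$. This gives
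\[
h(N,t)\geq h(N,\tau)+\lambda_R(t-\tau)-Ce(u)\, .
\]
Since $\Lambda\geq\lambda_R$, it now suffices to show that
\begin{equation}\label{eq:gain}
h(N,\tau)\geq R(u)+\Lambda(\tau-u)-Ce(u)\, .
\end{equation}
This is clear if $\tau=u$. Otherwise, the mirrored Lemma \ref{lem:regen} gives a path $\gamma'$ which ends in $B_R\times\{\tau\}$, starts in $B_L$ or at time $0$, and satisfies
\[
h(\gamma'_v,v)+w(\gamma'|_{[v,\tau]})\leq h(N,\tau)+C_1K^R_\tau\quad\text{for all }v\, .
\]
At time $\tau$, we have $\gamma'\geq\gamma-r$. At time $u$, or at the start of $\gamma'$ if this is later, we have $\gamma'\leq\gamma+r$. Both paths have jumps of size at most $r$, so $|\gamma_v-\gamma'_v|\leq r$ for some $v\in[u,\tau]$. Then
\[
h(\gamma'_v,v)\geq F(\gamma_v,v)-r\geq R(u)-2r+w(\gamma|_{[u,v]})\, .
\]
By \eqref{eq:K1}, we have $w(\gamma|_{[u,v]})\geq\Lambda(v-u)-K^R_u$ and $w(\gamma'|_{[v,\tau]})\geq\Lambda(\tau-v)-K^R_\tau$. This proves \eqref{eq:gain}, and hence \eqref{eq:large}.

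\emph{Step 3: Conclusion.}
By counting right rings, \eqref{eq:record} holds for real $u$ up to an error $Ce(u)$. Together with \eqref{eq:large}, we get
\[
3\delta(t-u)\leq Ck+C\theta(t-u)\, .
\]
For $\theta=\delta/C$, this bounds $t-u$ by a constant. By \eqref{eq:K1}, $N-x\leq r+7(t-u)+e(u)$ is then bounded by a constant as well.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:linear}]
Take $t$ from Proposition \ref{pro:confine}. Consider the following event for the time interval $(t,t+1]$. The jump clock of $N-k_1$ and the window clocks with $N-k_1-r\leq z\leq N$ are silent. The jump clocks of $N-k_1+1,\dots,N-1$ and the right clock ring exactly in a prescribed order which empties the last $k_1$ sites, with each right ring being an exit attempt.

This event is independent of the past, and its probability is a positive constant. If it occurs, two processes which agree on $\{1,\dots,N-k_1\}$ at time $t$ agree everywhere at time $t+1$. So the laws at time $C_4N+1$ from any two initial configurations have total-variation distance at most $1-c$. This distance is submultiplicative in time \cite[Chapter 4]{LPW}, which gives $\tmix\leq CN$.
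\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:paths}}

We may assume that $n+k$ is large. All paths in question live in an interval $I$ of length $n+2$ with integer endpoints, namely $[j-n-1,j+1]$ or $[j,j+n+2]$, depending on the order of the endpoints.

We first bound the number of switches. A \textbf{relaxed path} is defined like a path, except that it may also stay put when its jump clock rings. Every path extends to a relaxed path on $I$ by being constant outside its domain. Let $D$ be the total variation and $U$ the number of switches of a relaxed path, and set $a=21r/\kappa$. Consider the sum of $e^{D+aU}$ over all relaxed paths on $I$ which end at $x$, or over all those which start at $x$. We explore these paths from $x$ as a branching process. Jump clocks contribute a growth rate $2e$ to the expected sum, and window clocks contribute at most $(r+1)^2\varepsilon e^{r+a}$. For $\varepsilon$ small, the expectation is thus at most $e^{6(n+2)}$. In particular, the backward constructions in Lemma \ref{lem:trace} are almost surely finite. By Markov's inequality, with probability at least $1-e^{12-n-k}$, all our paths satisfy
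\begin{equation}\label{eq:DU}
D+aU\leq7n+k\, .
\end{equation}
This gives the second bound in \eqref{eq:K1}, as well as $3rU\leq\kappa(n+k)$.

Next, let $\hat h$ be the height function of an unperturbed TASEP on $\Z$, driven by the jump clocks. We start it at the beginning of $I$ from the Bernoulli measure of density $\varrho=(1\mp m)/2$. By \eqref{eq:update}, $\hat h$ increases by at most $1$ at a step and by at most $r$ at a switch. So a path $\gamma$ from $(y_1,t_1)$ to $(y_2,t_2)$ satisfies
\begin{equation}\label{eq:stationary}
w(\gamma)\geq\hat h(y_2,t_2)-\hat h(y_1,t_1)-3rU\, .
\end{equation}
The mean of this increment of $\hat h$ is $\pm m(y_2-y_1)+(\Lambda+3\kappa)(t_2-t_1)$ by \eqref{eq:constants}.

The increments of $\hat h$ are exponentially concentrated. At each time, its spatial increments are i.i.d. Moreover, the particle which is initially the first one to the right of $x$ jumps according to a Poisson process of rate $1-\varrho$, by Burke's theorem, see \cite[Section VIII.4]{L85}. The number of jumps across $x$ equals the current number of particles between $x$ and this particle. We apply Cram\'er's bound and a union bound. With probability at least $1-Ce^{-c(n+k)}$, all increments of $\hat h$ between points with integer times in $I$ and positions within $7n+k$ of $x$ differ from their means by at most $\kappa(n+k)/2$. Since $\hat h$ is non-decreasing in time, the lower bound extends to real times at an additive cost of $1$.

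We insert this in \eqref{eq:stationary}, with the sign for which $\pm m(y_2-y_1)=m|y_2-y_1|$. This gives
\[
w(\gamma)\geq(\Lambda+3\kappa)|t-u|+m|x-y|-2\kappa(n+k)\, ,
\]
which implies the first bound in \eqref{eq:K1}, since $n\leq|t-u|$ and $2\kappa\leq1$. \qed

\subsection{Proof of Lemma \ref{lem:inflow}}

Consider the unperturbed TASEP on the half-line with entry rate $\alpha_0$, started from the empty configuration. Its number of entries by time $t$, divided by $t$, converges almost surely to $\alpha_0(1-\alpha_0)$, see \cite{L75} and \cite[Lemma 5.1]{GNS}. The convergence also holds in $L^1$, by comparison with a Poisson process. Fix $\Lambda'\in(2\alpha_0(1-\alpha_0),\Lambda)$, and choose $b\in\N$ such that twice the expected number of entries by time $b$ is less than $\Lambda'b$. The updates of the unperturbed process are monotone in the heights and never lower a height. So additional entry attempts only increase the number of entries, and the same bound holds for all $\alpha\leq\alpha_0$.

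We cut time into blocks $(ib,(i+1)b]$. Let $Y_i^0$ be twice the number of entries during block $i$ for the unperturbed half-line TASEP which is empty at time $ib$. For $L>r$, let $E_i$ be the event that the following holds during block $i$:
\begin{itemize}
\item some bond in $\{r+1,\dots,L\}$ has a silent jump clock,
\item the window clocks with $0\leq z\leq L$ are silent,
\item all left rings are entry attempts.
\end{itemize}
On $E_i$, let $Y_i=Y_i^0$. Otherwise, let $Y_i$ be $2r$ times the number of left rings in the block.

On $E_i$, any process on the half-line or on a segment of size $N>L+r$ evolves to the left of the silent bond as an unperturbed TASEP. For a given height at $0$, the empty configuration has the largest height function. By monotonicity, $h(0,\cdot)$ increases by at most $Y_i^0$ during the block. Hence it increases by at most $Y_i$ in all cases.

The variables $Y_i$ are i.i.d. with uniformly bounded exponential moments. They do not increase when left rings are deleted. Choosing first $L$ large and then $\varepsilon$ small, we get $\E[Y_i]\leq\Lambda'b$ uniformly in $\alpha\leq\alpha_0$. Let $Z(u,t)$ be the sum of the $Y_i$ over the blocks contained in $(u,t]$, plus $2r$ times the number of left rings in the blocks containing $u$ or $t$. Both bounds in \eqref{eq:K2} now follow from Cram\'er's bound, as $\Lambda'<\Lambda$ and the left clock has rate less than $1$. \qed

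\end{document}
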